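\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\red}{\mathrm{r}}
\newcommand{\cb}{\mathrm{cb}}
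\newcommand{\Id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\title{Regular masas without conditional expectations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there are factors of type $\mathrm{II}_\infty$ and of every type $\mathrm{III}_\lambda$ that contain no regular maximal abelian subalgebra, with or without a normal conditional expectation.
In fact $L\Gamma\vt P$ has no such subalgebra whenever $\Gamma$ is a non-elementary relatively hyperbolic group and $P$ is a non-zero von Neumann algebra.
We also show that the crossed product of any free ergodic probability measure preserving action of such a group has a unique Cartan subalgebra up to unitary conjugacy.
No condition is placed on the peripheral subgroups.
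\end{abstract}

\maketitle

\section{Introduction}

Many von Neumann algebras are built from a commutative algebra together with a group of its symmetries.
Dixmier \cite{Dixmier} called a maximal abelian subalgebra (masa) \emph{regular} if the unitaries normalising it generate the ambient algebra, and it is an old question which factors contain one.
Regular masas in this sense appear, for example, in the work of Anderson and Bunce \cite{AndersonBunce} on Stone--Weierstrass theorems.
A regular masa that is also the range of a faithful normal conditional expectation is a \emph{Cartan subalgebra}, and Feldman and Moore \cite{FeldmanMoore} described these by measured equivalence relations.

In a $\mathrm{II}_1$ factor the expectation is automatic, and Voiculescu \cite{Voiculescu} proved that the free group factors have no regular masa.
Ozawa and Popa \cite{OzawaPopa} found a second proof, which was extended to hyperbolic groups by Chifan and Sinclair \cite{ChifanSinclair}, and to tensor products and crossed products by Popa and Vaes \cite{PopaVaes1,PopaVaes2}.
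Factors of type III without Cartan subalgebras were given by Shlyakhtenko \cite{Shlyakhtenko}, Houdayer and Ricard \cite{HoudayerRicard}, Boutonnet, Houdayer and Raum \cite{BHR}, and Isono \cite{Isono}.
These results use the normal expectation, whereas infinite factors often contain regular masas that have none.
To our knowledge, no infinite factor with separable predual was known to be without regular masas, and the question was undecided even for $L\FF_2\vt\BB(\ell^2)$.

A missing expectation is a familiar difficulty for $C^*$-algebras.
Taylor \cite{Taylor}, building on work of Pitts \cite{Pitts} and of Kwa\'sniewski and Meyer \cite{KwasMeyer}, extended Renault's reconstruction theorem to regular masas that need not admit a conditional expectation.
His approach is to use a generalised expectation with values in an injective algebra.
Such a map always exists, and maximal commutativity of the subalgebra controls where it vanishes.
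We consider the analogous masas in von Neumann algebras, and obtain the following result.
We call a group \emph{admissible} if it is non-elementary relatively hyperbolic, or if it is weakly amenable and properly proximal (see Definition~\ref{defn-admissible}).

\begin{introtheorem}[see Theorem~\ref{thm-noMasa} and Corollary~\ref{cor-allTypes}]\label{intro-1}
Let $\Gamma$ be an admissible group and let $P$ be a non-zero von Neumann algebra.
Then $L\Gamma\vt P$ contains no regular masa.
In particular, there are factors with separable predual and without regular masas of type $\mathrm{II}_\infty$ and of type $\mathrm{III}_\lambda$ for every $\lambda\in[0,1]$.
\end{introtheorem}

The method also says something about finite von Neumann algebras.
A group is \emph{Cartan-rigid} if, for each of its free ergodic probability measure preserving actions, $L^\infty(X)$ is the only Cartan subalgebra of the crossed product up to unitary conjugacy.
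Popa and Vaes \cite{PopaVaes1,PopaVaes2} proved this for free groups and non-elementary hyperbolic groups, and Boutonnet, Ioana and Peterson \cite{BIP} for all weakly amenable properly proximal groups.
Relatively hyperbolic groups need not be weakly amenable.
Among them, Cartan-rigidity was proved for free products by Ioana \cite{Ioana}, and for groups with residually finite peripheral subgroups by Chifan, Ioana and Kida \cite{CIK}, who pass to a hyperbolic quotient.
We remove all assumptions on the peripheral subgroups.
Example~\ref{eg-newGroups} gives groups to which none of these earlier results apply.

\begin{introtheorem}[see Theorem~\ref{thm-uniqueCartan}]\label{intro-2}
Every non-elementary relatively hyperbolic group is Cartan-rigid.
\end{introtheorem}

Our proof also uses maps that exist by injectivity.
In \cite{Taylor} the generalised expectation is unique, and so it is compatible with all normalisers.
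In our setting uniqueness fails, and most of the work goes into finding one map that is compatible with the normalisers.
Given a regular masa $A\subseteq L\Gamma\vt P$, we consider the crossed product of the commutant $A'$ by the normaliser of $A$.
This algebra is generated by the right regular representation of $\Gamma$ and an algebra $S$ commuting with it.
Maximal commutativity forces every equivariant generalised expectation $\ell^\infty(\Gamma)\to S'$ to vanish on $c_0(\Gamma)$.
By comparing standard forms, we find one that maps the functions on a boundary of $\Gamma$ into the crossed product itself.
Regularity then produces an invariant measure on that boundary, which is impossible.

Several ingredients come from elsewhere.
The comparison of standard forms rests on theorems of Christensen and Sinclair \cite{ChristensenSinclair} and of Bannon, Marrakchi and Ozawa \cite{BMO}.
It takes the place of the weak compactness arguments of \cite{OzawaPopa,OzawaExamples,PopaVaes1}, which need an expectation onto $A$.
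The use of the boundary follows \cite{PopaVaes2,BIP}.
The case $S=\CC$ of Proposition~\ref{prop-boundaryMap} is close to work of Ding and Peterson \cite{DingPeterson} on tempered representations of biexact groups.
The kernels in Section~\ref{sec-relhyp} are adapted from Ozawa's proof \cite{OzawaHyperbolic} that hyperbolic groups are weakly amenable.
For relatively hyperbolic groups these kernels do not vanish at infinity, and we use a generalised expectation to show that they nevertheless define normal maps.

\section{Tempered representations and generalised expectations}

Throughout, $\Gamma$ is a countably infinite group with left and right regular representations $\lambda$ and $\rho$, which generate the von Neumann algebras $L\Gamma$ and $R\Gamma$.
Their canonical traces are denoted by $\tau$.
We let $\Gamma$ act on $\ell^\infty(\Gamma)\subseteq\BB(\ell^2\Gamma)$ by left translation.
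We write $\otimes$ for the minimal tensor product of $C^*$-algebras and $\vt$ for the von Neumann tensor product, and we abbreviate `unital completely positive' to `ucp'.
Subalgebras and representations are unital.
For an inclusion $A\subseteq M$ of von Neumann algebras, $\Nn_M(A)$ is the group of unitaries $u\in M$ with $uAu^*=A$, and $A$ is \emph{regular} if $\Nn_M(A)''=M$.

\begin{example}
The masa $L^\infty(\TT)\subseteq\BB(L^2\TT)$ is normalised by the rotations and hence is regular.
It has no normal conditional expectation because it is diffuse.
It follows that $1\otimes L^\infty(\TT)$ is a diffuse abelian regular subalgebra of $L\FF_2\vt\BB(L^2\TT)$, although $L\FF_2$ has no such subalgebra \cite{Voiculescu}.
A proof of Theorem~\ref{intro-1} must therefore use maximality, and not only diffuseness.
\end{example}

The group $\Gamma$ is \emph{weakly amenable} if there are finitely supported functions $\varphi_n\to1$ pointwise such that the multipliers $m_n\colon\lambda_g\mapsto\varphi_n(g)\lambda_g$ of $C^*_\red(\Gamma)$ satisfy $\sup_n\|m_n\|_\cb<\infty$.
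Put
\[
\Sb(\Gamma):=\{f\in\ell^\infty(\Gamma): f-\rho_gf\rho_g^*\in c_0(\Gamma)\text{ for all }g\in\Gamma\}.
\]
The group $\Gamma$ is \emph{properly proximal} if $\Sb(\Gamma)/c_0(\Gamma)$ has no $\Gamma$-invariant state (see \cite[Theorem~4.3]{BIP}).
Such a group is not amenable.

\begin{definition}\label{defn-admissible}
We call $\Gamma$ \emph{admissible} if one of the following holds:
\begin{enumerate}[leftmargin=2cm]
\item[(A1)] $\Gamma$ is weakly amenable and properly proximal;
\item[(A2)] $\Gamma$ is \emph{non-elementary relatively hyperbolic}, that is, it is finitely generated, not virtually cyclic, and hyperbolic relative to a finite (possibly empty) family of proper subgroups.
\end{enumerate}
\end{definition}

A group satisfying (A2) is a non-elementary convergence group \cite{Bowditch}, and these are properly proximal \cite[Proposition~1.6]{BIP}.
Hence all admissible groups are properly proximal.

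\subsection{Singular representations}

By a \emph{tempered representation} we mean a representation $\sigma\colon C^*_\red(\Gamma)\otimes D\to\BB(H)$, where $D$ is a unital $C^*$-algebra and $H\neq0$.
Given $\sigma$, we always write
\[
\pi(g):=\sigma(\lambda_g\otimes1),\qquad S:=\sigma(1\otimes D)'',\qquad W:=(\pi(\Gamma)\cup S)''.
\]
The group $\Gamma$ acts on $S'$ and on $W\cap S'$ by $\Ad\pi$.

\begin{definition}
A positive operator $T\in S'$ is \emph{wandering} if the finite partial sums of $\sum_{g\in\Gamma}\pi(g)T\pi(g)^*$ are bounded.
We call $\sigma$ \emph{singular} if it has no non-zero wandering operator.
\end{definition}

A wandering operator $T$ gives a bounded operator
\begin{equation}\label{eq-intertwiner}
V\colon H\to\ell^2\Gamma\otimes H,\qquad V\xi=\sum_{g\in\Gamma}\delta_g\otimes T^{1/2}\pi(g)^*\xi.
\end{equation}
It satisfies $V^*V=\sum_g\pi(g)T\pi(g)^*$ and $V\pi(g)s=(\lambda_g\otimes s)V$ for $g\in\Gamma$ and $s\in S$.
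These identities only use that $\pi(\Gamma)$ and $T$ commute with $S$.

\begin{lemma}\label{lem-singular}
A tempered representation is non-singular if and only if there are non-zero central projections $z\in W$ and $z'\in L\Gamma\vt S$ and an isomorphism $zW\cong z'(L\Gamma\vt S)$ sending $z\pi(g)s$ to $z'(\lambda_g\otimes s)$.
In particular, singularity is unchanged if $H$ is replaced by another faithful normal representation of $W$.
\begin{proof}
The ${}^*$-algebra $\CC\Gamma\odot S$ acts on $H$ and on $\ell^2\Gamma\otimes H$, where it generates $W$ and $L\Gamma\vt S$ respectively.
The condition in the statement says that these two representations are not disjoint, that is, that there is a non-zero intertwiner $V$ between them.
A non-zero wandering operator yields one by \eqref{eq-intertwiner}.
Conversely, given $V$, let $e$ be the projection onto $\CC\delta_1$ and put $T:=V^*(e\otimes1)V$.
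Then $T\in S'$ and $\sum_g\pi(g)T\pi(g)^*=V^*V\neq0$.
\end{proof}
\end{lemma}

The next lemma will be applied to the peripheral cosets of a relatively hyperbolic group.

\begin{lemma}\label{lem-noParabolicMass}
Let $\sigma$ be singular and suppose that $W\cap S'$ has a faithful $\Gamma$-invariant state.
Let $Y$ be a $\Gamma$-set with infinite orbits in which any two distinct points have finite common stabiliser.
Let $(F_y)_{y\in Y}$ be positive operators in $S'$ with $\pi(g)F_y\pi(g)^*=F_{gy}$ and $\sum_yF_y\leq1$.
Then $F_y=0$ for all $y\in Y$.
\begin{proof}
Fix $y\neq y'$ and $t\in W'$, and let $n$ be the order of the common stabiliser of $y$ and $y'$.
The operator $T:=F_y^{1/2}t^*F_{y'}tF_y^{1/2}$ belongs to $S'$, and
\[
\sum_{g\in\Gamma}\pi(g)T\pi(g)^*\leq n\sum_{v,v'\in Y}F_v^{1/2}t^*F_{v'}tF_v^{1/2}\leq n\|t\|^2.
\]
So $T$ is wandering, whence $T=0$ and $F_{y'}tF_y=0$.
The projections $z_y$ onto the closed spans of $W'F_yH$ are therefore pairwise orthogonal.
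Their ranges are invariant under $W'$ and under $S$, so $z_y\in W\cap S'$.
Moreover $\pi(g)z_y\pi(g)^*=z_{gy}$.
Since orbits are infinite, an invariant state vanishes on each $z_y$.
Faithfulness gives $z_y=0$, and so $F_y=0$.
\end{proof}
\end{lemma}

\subsection{Generalised expectations}

A \emph{generalised expectation} for $\sigma$ is a $\Gamma$-equivariant ucp map $E\colon\ell^\infty(\Gamma)\to S'$.
It is not required to be normal.
As for the pseudoexpectations in \cite{Pitts,Taylor}, existence is a consequence of injectivity.
We record it together with a dilation.

\begin{lemma}\label{lem-dilation}
Every tempered representation has a generalised expectation.
Moreover, there is a Hilbert space $\tilde H\supseteq H$ carrying a representation $\mu$ of $\ell^\infty(\Gamma)$, a unitary representation $\tilde\pi$ of $\Gamma$, and a normal representation of $S$ commuting with both, such that:
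\begin{enumerate}
\item the representations of $\Gamma$ and $S$ extend those on $H$;
\item $\tilde\pi(g)\mu(f)\tilde\pi(g)^*=\mu(g\cdot f)$ for $g\in\Gamma$ and $f\in\ell^\infty(\Gamma)$;
\item\label{it-minimal} a projection in $\mu(\ell^\infty(\Gamma))''$ is zero if its compression to $H$ is zero.
\end{enumerate}
If $\sigma$ is singular then $\mu$ vanishes on $c_0(\Gamma)$.
\begin{proof}
By Arveson's theorem, $\sigma$ extends to a ucp map $\BB(\ell^2\Gamma)\otimes D\to\BB(H)$, and this map has $C^*_\red(\Gamma)\otimes D$ in its multiplicative domain.
Its restriction $E$ to $\ell^\infty(\Gamma)\otimes1$ is therefore equivariant and takes values in $S'$.

Let $\tilde H=\ell^\infty(\Gamma)\otimes_EH$ and $\mu$ form the minimal Stinespring dilation of $E$, with $H$ identified with $1\otimes H$.
Set $\tilde\pi(g)(f\otimes\xi):=g\cdot f\otimes\pi(g)\xi$ and $s(f\otimes\xi):=f\otimes s\xi$.
These are well defined because $E$ is equivariant and its range commutes with $S$.
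The formula $\langle s(f\otimes\xi),f'\otimes\xi'\rangle=\langle E(\overline{f'}f)s\xi,\xi'\rangle$ shows that $S$ acts normally.
Properties (1) and (2) are clear, and (3) holds because $\mu(\ell^\infty(\Gamma))$ is commutative and $\mu(\ell^\infty(\Gamma))H$ is total in $\tilde H$.
Finally, $E(1_{\{g\}})$ is wandering for each $g\in\Gamma$, so the last claim follows from (3).
\end{proof}
\end{lemma}

\section{Boundary maps}

In general the values of $E$ do not lie in $W$.
We now give a condition under which there is a generalised expectation mapping $\Sb(\Gamma)$ into $W$.

\begin{definition}
A tempered representation is \emph{approximable} if there are functions $\varphi_n\colon\Gamma\to\CC$ converging pointwise to $1$ and normal maps $\Psi_n\colon L\Gamma\vt S\to W$ such that $\sup_n\|\Psi_n\|_\cb<\infty$ and
\[
\Psi_n(\lambda_g\otimes s)=\varphi_n(g)\pi(g)s\qquad\text{for all }g\in\Gamma,\ s\in S.
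\]
\end{definition}

\begin{lemma}\label{lem-weaklyAmenable}
If $\Gamma$ is weakly amenable then every tempered representation is approximable.
\begin{proof}
Let $\varphi_n$ and $m_n$ witness weak amenability.
The finite sum
\[
\Psi_n(x):=\sum_{g\in\Gamma}\varphi_n(g)\,\pi(g)\,(\tau\otimes\Id)\big((\lambda_g^*\otimes1)x\big)
\]
defines a normal map $L\Gamma\vt S\to W$.
Let $q\colon C^*_\red(\Gamma)\otimes D\to L\Gamma\vt S$ be the canonical ${}^*$-homomorphism.
Then $\Psi_n\circ q=\sigma\circ(m_n\otimes\Id)$.
Since $q$ is a complete quotient map onto a weakly dense $C^*$-subalgebra, Kaplansky's density theorem gives $\|\Psi_n\|_\cb\leq\|m_n\|_\cb$.
\end{proof}
\end{lemma}

We write $L^2(N)$ for the standard form of a von Neumann algebra $N$ and $J_N$ for its conjugation.
We need two known results.

\begin{theorem}[{\cite{ChristensenSinclair}, \cite[Appendix]{BMO}}]\label{thm-cbProjection}
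Let $N_0\subseteq N_1$ be von Neumann algebras and suppose that there is a completely bounded projection of $N_1$ onto $N_0$.
Then there is a conditional expectation $N_1\to N_0$, not necessarily normal.
Consequently, for all $a_1,b_1,\dots,a_k,b_k\in N_0$,
\[
\Big\|\sum_ja_jJ_{N_0}b_jJ_{N_0}\Big\|_{\BB(L^2(N_0))}\leq\Big\|\sum_ja_jJ_{N_1}b_jJ_{N_1}\Big\|_{\BB(L^2(N_1))}.
\]
\end{theorem}

The first assertion is due to Christensen and Sinclair; see also \cite[Chapters~22 and~23]{Pisier} for the approach of Pisier and Haagerup.
The second says that $L^2(N_0)$ is weakly contained in $L^2(N_1)$ as an $N_0$-bimodule.
It is shown in \cite{BMO} to be equivalent to the existence of a conditional expectation.

\begin{theorem}[{\cite{Raynaud}, see also \cite[Section~3]{AndoHaagerup}}]\label{thm-ultrapower}
Let $N$ be a von Neumann algebra and let $\omega$ be a free ultrafilter on $\NN$.
Let $\Uu$ be the von Neumann algebra generated by $\ell^\infty(\NN,N)$ on the Hilbert space ultrapower $L^2(N)_\omega$.
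Then $\Uu$ is in standard form, and $J_\Uu$ is the ultrapower of $J_N$.
The predual of $\Uu$ is the Banach space ultrapower of $N_*$, with pairing $\langle(x_n),(\psi_n)\rangle=\lim_\omega\psi_n(x_n)$.
\end{theorem}

\begin{lemma}\label{lem-standardForms}
Let $\sigma$ be approximable and put $N:=L\Gamma\vt S$.
There is a ucp map $\Theta\colon\BB(L^2(N))\to\BB(L^2(W))$ such that, for all $g\in\Gamma$ and $s\in S$,
\[
\Theta(\lambda_g\otimes s)=\pi(g)s,\qquad\Theta\big(J_N(\lambda_g\otimes s)J_N\big)=J_W\pi(g)sJ_W.
\]
\begin{proof}
Let $C:=\CC\Gamma\odot S\subseteq N$, and let $\theta\colon C\to W$ be the ${}^*$-homomorphism $\lambda_g\otimes s\mapsto\pi(g)s$.
Let $\Uu$ be as in Theorem~\ref{thm-ultrapower}, and embed $C$ in $\Uu$ as constant sequences.
The adjoint of the map $W_*\to\Uu_*$, $\psi\mapsto(\psi\circ\Psi_n)_n$, is a normal map $\Psi\colon\Uu\to W$ sending $(x_n)$ to the weak${}^*$ limit $\lim_\omega\Psi_n(x_n)$.
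It is completely bounded by Kaplansky's density theorem, and $\Psi|_C=\theta$.

By normality, $\Psi$ restricts to a normal ${}^*$-homomorphism from the weak closure $\overline C\subseteq\Uu$ onto $W$.
So there is a central projection $z\in\overline C$ such that $\Psi$ maps $z\overline C$ isomorphically onto $W$.
Let $\iota$ be the inverse isomorphism, so that $\iota(\theta(c))=zc$ for $c\in C$.
Then $\iota\circ\Psi$ restricts to a completely bounded projection of $z\Uu z$ onto $z\overline C$.
The standard form of $z\Uu z$ is the range of $zJ_\Uu zJ_\Uu$, and this projection commutes with $C$ and with $J_\Uu CJ_\Uu$.
For $a_j,b_j\in C$, Theorem~\ref{thm-cbProjection} now gives
\[
\Big\|\sum_j\theta(a_j)J_W\theta(b_j)J_W\Big\|\leq\Big\|\sum_ja_jJ_\Uu b_jJ_\Uu\Big\|=\Big\|\sum_ja_jJ_Nb_jJ_N\Big\|.
\]
Thus $aJ_NbJ_N\mapsto\theta(a)J_W\theta(b)J_W$ defines a representation of $C^*(C,J_NCJ_N)$.
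We take $\Theta$ to be any ucp extension of it to $\BB(L^2(N))$.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop-boundaryMap}
If $\sigma$ is singular and approximable then there is a $\Gamma$-equivariant ucp map $\Sb(\Gamma)/c_0(\Gamma)\to W\cap S'$.
\begin{proof}
By Lemma~\ref{lem-singular} we may assume that $H=L^2(W)$.
We have $L^2(N)=\ell^2\Gamma\otimes L^2(S)$ and $J_N(\lambda_g\otimes s)J_N=\rho_g\otimes J_SsJ_S$.
Let $\Theta$ be as in Lemma~\ref{lem-standardForms}, and put $\Phi(f):=\Theta(f\otimes1)$ for $f\in\ell^\infty(\Gamma)$.
The operators $\lambda_g\otimes s$ and $\rho_g\otimes J_SsJ_S$ lie in the multiplicative domain of $\Theta$.
Hence $\Phi$ is a generalised expectation, its range commutes with $J_WSJ_W$, and
\[
\Phi(\rho_gf\rho_g^*)=(J_W\pi(g)J_W)\,\Phi(f)\,(J_W\pi(g)J_W)^*.
\]
Each $\Phi(1_{\{g\}})$ is wandering, so $\Phi$ vanishes on $c_0(\Gamma)$.
For $f\in\Sb(\Gamma)$ it follows that $\Phi(f)$ also commutes with $J_W\pi(\Gamma)J_W$.
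Therefore $\Phi(f)\in(J_WWJ_W)'=W$.
\end{proof}
\end{proposition}

\section{Relatively hyperbolic groups}\label{sec-relhyp}

In this section $\Gamma$ satisfies (A2).
We prove the following substitute for Lemma~\ref{lem-weaklyAmenable}.

\begin{theorem}\label{thm-relHypApprox}
Let $\sigma$ be a singular tempered representation, and suppose that $W\cap S'$ has a faithful $\Gamma$-invariant state.
Then $\sigma$ is approximable.
\end{theorem}

The proof needs three lemmata.
Lemmata~\ref{lem-twoCosets} and~\ref{lem-kernel} are geometric.
Lemma~\ref{lem-tight} says that, as seen by a generalised expectation, the relative Cayley graph behaves like a locally finite graph.

\subsection{The relative Cayley graph}

Let $\Lambda_1,\dots,\Lambda_m$ be the peripheral subgroups.
We may discard the finite ones.
Fix a finite symmetric generating set $\Sigma\not\ni1$ of $\Gamma$, with left invariant word metric $d_\Sigma$.
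The relative Cayley graph has vertex set $\Gamma$ and edges labelled by the disjoint union of $\Sigma$ and the sets $\Lambda_i\setminus\{1\}$.
We denote its metric by $d$, so that $d\leq d_\Sigma$, and all geodesics are taken in this graph.
We use the following results of Osin, in which $\nu\geq1$ is a fixed integer.

\begin{enumerate}[leftmargin=1.5cm]
\item[(O1)] Distinct peripheral cosets $w\Lambda_i$ have finite common stabiliser \cite[Proposition~2.36]{OsinMemoir}.
In particular, each $\Lambda_i$ has infinite index.
\item[(O2)] Every vertex on one side of a geodesic triangle is within $d_\Sigma$-distance $\nu$ of a vertex on one of the other two sides \cite[Theorem~3.26]{OsinMemoir}.
\item[(O3)] Suppose that one side of a geodesic polygon with at most five sides is a single edge from $a$ to $w$ with label in $\Lambda_i$.
Suppose that no other edge of the polygon with label in $\Lambda_i$ has its endpoints in $a\Lambda_i$.
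Then $d_\Sigma(a,w)\leq\nu$ \cite[Proposition~3.2]{OsinFillings}.
\end{enumerate}

A \emph{cell} is either a peripheral coset or a set $\{w,ws\}$ with $w\in\Gamma$ and $s\in\Sigma$.
Two elements satisfy $d(w,w')\leq1$ exactly when they lie in a common cell, and each element lies in at most $m+|\Sigma|$ cells.
For a cell $Z$ and $p\in\Gamma$, let $\pr_Z(p)$ be the non-empty set of points of $Z$ at minimal $d$-distance from $p$.

\begin{lemma}\label{lem-twoCosets}
For distinct peripheral cosets $Z$ and $Z'$ there is a finite set $F\subseteq\Gamma$ such that every $p\in\Gamma$ satisfies $\pr_Z(p)\subseteq F$ or $\pr_{Z'}(p)\subseteq F$.
\begin{proof}
Choose $a\in Z$ and $a'\in Z'$ with $d(a,a')=d(Z,Z')$, and let $F$ be the set of points within $d_\Sigma$-distance $\nu$ of $\{a,a'\}$.
Given $p$, we may assume by symmetry that $d(p,Z)\geq d(p,Z')$.
Let $w\in\pr_Z(p)$ with $w\neq a$, and pick $w'\in\pr_{Z'}(p)$.
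Form a geodesic polygon with successive vertices $a,w,p,w',a'$, omitting any trivial side.
For the sides $[a,w]$ and $[w',a']$ we use the peripheral edges belonging to $Z$ and $Z'$.

By minimality, the sides $[w,p]$ and $[a',a]$ each have only one vertex in $Z$.
The side $[p,w']$ has at most one vertex in $Z$, since $d(p,Z)\geq d(p,w')$.
The edge $[w',a']$ belongs to the coset $Z'\neq Z$.
So (O3) applies and gives $w\in F$.
\end{proof}
\end{lemma}

Choose a geodesic $\gamma_{1,p}$ from $1$ to $p$ for each $p\in\Gamma$, and put $\gamma_{x,p}:=x\gamma_{1,x^{-1}p}$.
We write $\gamma_{x,p}(j)$ for its $j$-th vertex, with $\gamma_{x,p}(j)=p$ for $j\geq d(x,p)$.
We say that a point is \emph{near} a geodesic if it is within $d_\Sigma$-distance $\nu$ of one of its vertices.
For $k\in\ZZ$ put
\[
\Tt_k(x,p):=\{Z\text{ a cell}: d(x,Z)=k\text{ and }Z\text{ contains a point near }\gamma_{x,p}\},
\]
which is empty for $k<0$.
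Only the vertices $u$ of $\gamma_{x,p}$ with $|d(x,u)-k|\leq\nu+1$ contribute to this set.
So the sets $\Tt_k(x,p)$ have uniformly bounded size, and $\Tt_k(x,p)$ is determined by $\gamma_{x,p}(0),\dots,\gamma_{x,p}(k+\nu+1)$.

Put $R:=4\nu+4$ and $d_0(x,y):=\max\{d(x,y)-1,0\}$.
Let $\Ff$ be the set of finite sets of cells, and consider the $\Gamma$-set $I:=(\Ff\setminus\{\emptyset\})\times\Ff^R$.

\begin{lemma}[cf.\ \cite{OzawaHyperbolic}]\label{lem-kernel}
There are a constant $\kappa$ and vectors $\zeta^\pm_k(x,p)\in\ell^2(I)$, for $k\geq0$ and $x,p\in\Gamma$, with the following properties:
\begin{enumerate}
\item $\|\zeta_k^\pm(x,p)\|^2\leq\kappa$ and $\zeta_k^\pm(gx,gp)=g\cdot\zeta_k^\pm(x,p)$ for $g\in\Gamma$;
\item\label{it-local} $\zeta_k^\pm(x,p)$ is determined by $\gamma_{x,p}(0),\dots,\gamma_{x,p}(k+R+\nu+1)$;
\item\label{it-orth} for either sign, $\zeta_k^\pm(x,p)\perp\zeta_{k'}^\pm(x,p)$ if $|k-k'|>R$;
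\item\label{it-sum} if $0\leq n\leq d(x,p)$ then
\[
\sum_{k+l=n}\langle\zeta_k^+(x,p),\zeta_l^-(y,p)\rangle=\begin{cases}1,&d_0(x,y)\leq n,\\0,&\text{otherwise.}\end{cases}
\]
\end{enumerate}
\begin{proof}
We suppress $p$ from the notation and put $\Vv_l(y):=\bigcup_{j=l-R}^{l}\Tt_j(y)$.
Fix $x,y\in\Gamma$ and $0\leq n\leq d(x,p)$, and let
\[
K:=\{k\in\ZZ:\Tt_k(x)\cap\Vv_{n-k}(y)\neq\emptyset\}\subseteq\{0,\dots,n\}.
\]
We claim that $K\neq\emptyset$ if and only if $d_0(x,y)\leq n$, and that $K$ has diameter at most $R$.

A cell in $\Tt_k(x)\cap\Tt_j(y)$ has diameter one, so $d_0(x,y)\leq k+j$.
Hence $K\neq\emptyset$ implies $d_0(x,y)\leq n$.
For the converse, assume that $d_0(x,y)\leq n$.
We must find $k$ and $j$ with $\Tt_k(x)\cap\Tt_j(y)\neq\emptyset$ and $n-R\leq k+j\leq n$.

We first find such $k$ and $j$ with $k+j=d_0(x,y)$.
If $x=y$, any cell containing $x$ will do.
Otherwise fix a geodesic $[x,y]$.
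By (O2), each of its vertices is near $\gamma_{x,p}$ or near $\gamma_{y,p}$.
So it has consecutive vertices $w,w'$, in this order, with $w$ near $\gamma_{x,p}$ and $w'$ near $\gamma_{y,p}$.
A cell containing both lies in $\Tt_k(x)\cap\Tt_j(y)$ with $k+j\leq d(x,y)-1$, as required.
This settles the case $n\leq d_0(x,y)+R$.

If $n>d_0(x,y)+R$, consider $h(u):=d(x,u)+d(u,y)$ as $u$ runs along $\gamma_{x,p}$.
This function starts at $d(x,y)$, ends at a value at least $n$, and changes by at most $2$ at each step.
So some vertex $u$ has $h(u)\in\{n-1,n\}$.
Then $h(u)>d(x,y)+2\nu$, so $u$ is not near $[x,y]$, and by (O2) it is near $\gamma_{y,p}$.
Any cell containing $u$ therefore lies in $\Tt_k(x)\cap\Tt_j(y)$ with $n-3\leq k+j\leq n$.

To bound the diameter of $K$, note that $Z\in\Tt_k(x)$ implies $-1\leq k+d(Z,p)-d(x,p)\leq2\nu$.
Thus $\Tt_k(x)\cap\Tt_j(y)\neq\emptyset$ forces $k-j$ to be within $2\nu+1$ of $d(x,p)-d(y,p)$.
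For $k\in K$ there is such a $j$ with $2k-n\leq k-j\leq2k-n+R$.
Hence any two elements of $K$ differ by at most $2\nu+1+R/2\leq R$.
This proves the claim.

For $U\in\Ff$, define vectors in $\ell^2(\Ff)$ and in $\ell^2(\Ff\setminus\{\emptyset\})$ by
\[
\eta_U^\pm:=\sum_{F\subseteq U}(\pm1)^{|F|}\delta_F,\qquad\xi_U^\pm:=\pm(\eta_U^\pm-\delta_\emptyset).
\]
Then $\langle\eta_U^+,\eta_{U'}^-\rangle$ is $1$ if $U\cap U'=\emptyset$ and $0$ otherwise, and $\langle\xi_U^+,\xi_{U'}^-\rangle=1-\langle\eta_U^+,\eta_{U'}^-\rangle$.
Put
\begin{align*}
\zeta_k^+(x,p)&:=\xi^+_{\Tt_k(x)}\otimes\eta^+_{\Tt_{k+1}(x)}\otimes\dots\otimes\eta^+_{\Tt_{k+R}(x)},\\
\zeta_l^-(y,p)&:=\xi^-_{\Vv_l(y)}\otimes\eta^-_{\Vv_{l-1}(y)}\otimes\dots\otimes\eta^-_{\Vv_{l-R}(y)}.
\end{align*}
Properties (1) and (2) follow from the corresponding properties of the sets $\Tt_k$.
For (3), the first tensor factors are indexed by disjoint sets of cells and so are orthogonal.
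Finally, $\langle\zeta_k^+(x,p),\zeta_{n-k}^-(y,p)\rangle$ is $1$ if $k\in K$ and $k+1,\dots,k+R\notin K$, and is $0$ otherwise.
By the claim, the first case occurs exactly when $k=\max K$, which gives (4).
\end{proof}
\end{lemma}

\subsection{Tight maps}

Let $\sigma$ be as in Theorem~\ref{thm-relHypApprox}, and let $(\tilde H,\mu,\tilde\pi)$ be given by Lemma~\ref{lem-dilation}.
For a condition on $p\in\Gamma$ we write $\mu[\,\cdots]$ for the image under $\mu$ of the indicator function of the set where it holds.
This is a finitely additive projection-valued measure.
We call a map $f$ from $\Gamma$ to a set \emph{tight} if $\sum_v\mu[f(p)=v]=1$ in the strong topology.
All these projections commute, so any function of finitely many tight maps is tight.

\begin{lemma}\label{lem-tight}
For every cell $Z$, every $x\in\Gamma$ and every $j\geq0$:
\begin{enumerate}
\item $\sum_F\mu[\pr_Z(p)=F]=1$, where $F$ runs over the finite subsets of $Z$;
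\item the map $p\mapsto\gamma_{x,p}(j)$ is tight;
\item $\mu[d(x,p)\leq j]=0$.
\end{enumerate}
\begin{proof}
Assertion (1) is trivial for finite cells.
For a peripheral coset $Z$ put
\[
q_Z:=1-\sum_{F}\mu[\pr_Z(p)=F]=\inf_{F}\mu[\pr_Z(p)\not\subseteq F],
\]
with $F$ finite.
These projections commute with $S$ and satisfy $\tilde\pi(g)q_Z\tilde\pi(g)^*=q_{gZ}$.
They are pairwise orthogonal by Lemma~\ref{lem-twoCosets}.
By (O1), Lemma~\ref{lem-noParabolicMass} applies to their compressions to $H$, so these vanish.
Hence $q_Z=0$ by Lemma~\ref{lem-dilation}(\ref{it-minimal}).

We prove (2) by induction, the case $j=0$ being trivial.
Suppose that $\gamma_{x,p}(j)=w$ and $\gamma_{x,p}(j+1)=w'\neq w$, and let $Z$ be a cell containing both.
Every point of $Z$ is at distance at least $d(w,p)-1=d(w',p)$ from $p$, so $w'\in\pr_Z(p)$.
Now consider the subsets of $\Gamma$ obtained by prescribing the value $w$ of $\gamma_{x,p}(j)$, and a finite value of $\pr_Z(p)$ for each of the finitely many cells $Z\ni w$.
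Their projections sum to $1$, by (1) and the inductive hypothesis.
On each of them $\gamma_{x,p}(j+1)$ takes only finitely many values, so this map is tight.

For (3), the conditions $d(x,p)\leq j$ and $\gamma_{x,p}(j)=w$ together force $p=w$.
Since $\mu$ vanishes on $c_0(\Gamma)$, the projection $\mu[d(x,p)\leq j]$ is orthogonal to every $\mu[\gamma_{x,p}(j)=w]$.
It is therefore zero by (2).
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem~\textup{\ref{thm-relHypApprox}}]
Let $H_1:=\tilde H\otimes\ell^2(I)$.
Let $U$ be the diagonal representation of $\Gamma$ on $H_1$, and let $S$ act on the first factor.
We first construct a normal ucp map
\[
\Pi\colon L\Gamma\vt S\to\BB(H_1)\qquad\text{with}\qquad\Pi(\lambda_g\otimes s)=U_gs.
\]
For $i\in I$ and $p\in\Gamma$, let $c(i,p)\subseteq\Gamma$ be the union of the sets $\pr_Z(p)$ over the cells $Z$ in the first coordinate of $i$.
This set is non-empty and $c(gi,gp)=g\,c(i,p)$.
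Write $e_i$ for the projection onto $\CC\delta_i$ and put
\[
T_g:=\sum_{i\in I}\ \sum_{F\ni g}\frac1{|F|}\,\mu[c(i,p)=F]\otimes e_i,
\]
where $F$ runs over finite subsets of $\Gamma$.
Then $T_g$ commutes with $S$ and $U_gT_1U_g^*=T_g$.
Lemma~\ref{lem-tight}(1) gives $\sum_gT_g=1$.
So \eqref{eq-intertwiner} yields an isometry $V\colon H_1\to\ell^2\Gamma\otimes H_1$ with $VU_gs=(\lambda_g\otimes s)V$.
Since $L\Gamma\vt S$ acts normally on $\ell^2\Gamma\otimes H_1$, we may take $\Pi(a):=V^*aV$.

A bounded tight map $\zeta\colon\Gamma\to\ell^2(I)$ defines a bounded operator
\[
[\zeta]\colon\tilde H\to H_1,\qquad[\zeta]\xi=\sum_v\mu[\zeta(p)=v]\xi\otimes v,
\]
which intertwines the actions of $S$.
For two such maps we have
\begin{equation}\label{eq-innerProducts}
[\zeta']^*[\zeta]=\mu\big(p\mapsto\langle\zeta(p),\zeta'(p)\rangle\big).
\end{equation}
Indeed, both sides act as the scalar $\langle v,v'\rangle$ on the range of $\mu[\zeta(p)=v,\ \zeta'(p)=v']$, and these projections sum to $1$.

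The maps $\zeta_k^\pm(x,\cdot)$ are tight by Lemmata~\ref{lem-kernel}(\ref{it-local}) and~\ref{lem-tight}(2).
Put $Y_k^\pm(x):=[\zeta_k^\pm(x,\cdot)]$.
Then $\|Y_k^\pm(x)\|^2\leq\kappa$ and $U_gY_k^\pm(1)=Y_k^\pm(g)\tilde\pi(g)$.
The identity in Lemma~\ref{lem-kernel}(\ref{it-sum}) holds for all $p$ with $d(x,p)\geq n$, and the remaining $p$ form a $\mu$-null set by Lemma~\ref{lem-tight}(3).
Hence \eqref{eq-innerProducts} gives, for all $n\geq0$,
\begin{equation}\label{eq-operatorKernel}
\sum_{k+l=n}Y_l^-(y)^*Y_k^+(x)=\begin{cases}1,&d_0(x,y)\leq n,\\0,&\text{otherwise.}\end{cases}
\end{equation}

For $0<r<1$ define $Y^\pm\colon H\to H_1$ by $Y^\pm:=\sqrt{1-r}\,\sum_{k\geq0}r^kY_k^\pm(1)|_H$.
By \eqref{eq-innerProducts} and Lemma~\ref{lem-kernel}(\ref{it-orth}),
\[
\|Y^\pm\|^2\leq(1-r)\kappa\sum_{|k-k'|\leq R}r^{k+k'}\leq(1-r)\kappa(2R+1)\sum_{k\geq0}r^{2k}\leq\kappa(2R+1).
\]
So $\Psi_r(a):=(Y^-)^*\Pi(a)Y^+$ is a normal map $L\Gamma\vt S\to\BB(H)$ with $\|\Psi_r\|_\cb\leq\kappa(2R+1)$.
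Using \eqref{eq-operatorKernel} with $x=g$ and $y=1$, we compute
\[
\Psi_r(\lambda_g\otimes s)=(1-r)\sum_{n\geq d_0(g,1)}r^n\,\pi(g)s=r^{d_0(g,1)}\pi(g)s.
\]
By normality $\Psi_r$ takes values in $W$.
Letting $r\to1$ along a sequence shows that $\sigma$ is approximable.
\end{proof}

\section{Regular subalgebras}

We now let $\Gamma$ be any admissible group, and combine the previous two sections.

\begin{proposition}\label{prop-nonSingular}
Let $\sigma$ be a tempered representation such that $W\cap S'$ has a faithful $\Gamma$-invariant state.
Then $\sigma$ is not singular.
\begin{proof}
If $\sigma$ were singular, it would be approximable by Lemma~\ref{lem-weaklyAmenable} or Theorem~\ref{thm-relHypApprox}.
Composing the map of Proposition~\ref{prop-boundaryMap} with the invariant state would then contradict proper proximality.
\end{proof}
\end{proposition}

Let $P\subseteq\BB(H_0)$ be a non-zero von Neumann algebra, and let $A$ be an injective von Neumann subalgebra of $M:=L\Gamma\vt P$, acting on $H:=\ell^2\Gamma\otimes H_0$.
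Injective von Neumann algebras are semidiscrete, so multiplication $A'\odot A\to\BB(H)$ is continuous for the minimal norm (see \cite[Theorems~3.8.5 and~9.3.4]{BrownOzawa}).
For abelian $A$ this is simply nuclearity.
With $D:=P'\otimes A$ we obtain a tempered representation
\[
\sigma_A\colon C^*_\red(\Gamma)\otimes D\to\BB(H),\qquad\sigma_A(\lambda_g\otimes b\otimes a)=(\rho_g\otimes b)a.
\]
For this representation $\pi(g)=\rho_g\otimes1$, and since $M'=R\Gamma\vt P'$ we have
\begin{equation}\label{eq-commutants}
S'=A'\cap(\BB(\ell^2\Gamma)\vt P),\qquad W=(A'\cap M)'.
\end{equation}
The next result brings in the normalisers by absorbing them into $S$.

\begin{proposition}\label{prop-normaliser}
If $\Nn_M(A)'\cap(\BB(\ell^2\Gamma)\vt P)$ has a faithful state that is invariant under $\Ad(\rho_g\otimes1)$ for all $g\in\Gamma$, then $\sigma_A$ is not singular.
\begin{proof}
Regard $\Gg:=\Nn_M(A)$ as a discrete group.
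It acts on $D$ by $\Id\otimes\Ad u$ and on $W$ by $\Ad u$.
The latter action fixes $\pi(\Gamma)$ pointwise, and $\sigma_A$ is equivariant.
So $\sigma_A$ induces a tempered representation
\[
\hat\sigma\colon C^*_\red(\Gamma)\otimes(D\rtimes_\red\Gg)=(C^*_\red(\Gamma)\otimes D)\rtimes_\red\Gg\to W\rtimes\Gg\subseteq\BB(H\otimes\ell^2\Gg).
\]
Its associated algebras are the von Neumann crossed products $\hat S=S\rtimes\Gg$ and $\hat W=W\rtimes\Gg$.

The canonical conditional expectation $\hat W\to W$ is faithful, $W$-bimodular and $\Gg$-equivariant.
It therefore restricts to a faithful $\Gamma$-equivariant ucp map
\[
\hat W\cap\hat S'\to S'\cap\Gg'\subseteq\Nn_M(A)'\cap(\BB(\ell^2\Gamma)\vt P).
\]
Hence $\hat W\cap\hat S'$ has a faithful invariant state.
By Proposition~\ref{prop-nonSingular}, $\hat\sigma$ has a non-zero wandering operator.
This operator commutes with $S\subseteq\hat S$, so it is also wandering for the faithful normal representation of $W$ on $H\otimes\ell^2\Gg$.
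Lemma~\ref{lem-singular} shows that $\sigma_A$ is not singular.
\end{proof}
\end{proposition}

\subsection{Absence of regular masas}

\begin{theorem}\label{thm-noMasa}
Let $\Gamma$ be admissible, let $P$ be a non-zero von Neumann algebra, and let $A$ be a regular injective von Neumann subalgebra of $M=L\Gamma\vt P$.
Then $A'\cap M$ is not injective.
In particular, $M$ contains no regular masa.
\begin{proof}
Suppose that $A'\cap M$ is injective.
The hypotheses are preserved on multiplying $A$ and $M$ by a central projection of $P$, so we may assume that the centre $Z(P)$ has a faithful normal state $\psi$.
By regularity,
\[
\Nn_M(A)'\cap(\BB(\ell^2\Gamma)\vt P)=M'\cap(\BB(\ell^2\Gamma)\vt P)=R\Gamma\vt Z(P),
\]
and $\tau\otimes\psi$ is a faithful invariant state on this algebra.
So $\sigma_A$ is not singular by Proposition~\ref{prop-normaliser}.
By \eqref{eq-commutants}, $W$ is the commutant of an injective von Neumann algebra and hence is injective.
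Lemma~\ref{lem-singular} now gives a non-zero central projection $z\in L\Gamma\vt S$ such that $z(L\Gamma\vt S)$ is injective.

Let $E$ be a conditional expectation from $z\BB(\ell^2\Gamma\otimes H)z$ onto $z(L\Gamma\vt S)$.
Choose a normal state $\chi$ on $S$ with $(\tau\otimes\chi)(z)>0$.
Then $f\mapsto(\tau\otimes\chi)\big(E(z(f\otimes1)z)\big)$ is a non-zero positive invariant functional on $\ell^\infty(\Gamma)$.
This is impossible, as $\Gamma$ is not amenable.
\end{proof}
\end{theorem}

\begin{corollary}\label{cor-allTypes}
There are factors with separable predual and without regular masas of type $\mathrm{II}_\infty$ and of type $\mathrm{III}_\lambda$ for every $\lambda\in[0,1]$.
\begin{proof}
Take $L\FF_2\vt P$, where $P$ is $\BB(\ell^2)$ or a factor of type $\mathrm{III}_\lambda$ with separable predual.
Tensoring with a $\mathrm{II}_1$ factor does not change the flow of weights.
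\end{proof}
\end{corollary}

\subsection{Uniqueness of Cartan subalgebras}

Let $A$ and $B$ be von Neumann subalgebras of a tracial von Neumann algebra $(P,\tau_P)$, and let $E_B$ be the trace-preserving conditional expectation onto $B$.
Following Popa \cite[Theorem~2.1 and Corollary~2.3]{PopaRigidity}, we write $A\prec_PB$ if there is no net of unitaries $a_i\in A$ with $\|E_B(xa_iy)\|_2\to0$ for all $x,y\in P$.
Two Cartan subalgebras of a $\mathrm{II}_1$ factor $P$ with $A\prec_PB$ are unitarily conjugate \cite[Theorem~A.1]{PopaBetti}.

\begin{theorem}\label{thm-uniqueCartan}
Let an admissible group $\Gamma$ act by trace-preserving automorphisms on a tracial von Neumann algebra $B$, and put $P:=B\rtimes\Gamma$.
Then every regular injective von Neumann subalgebra $A\subseteq P$ satisfies $A\prec_PB$.
In particular, $\Gamma$ is Cartan-rigid.
\begin{proof}
As in \cite{PopaVaes1}, we use the normal embedding $\Delta\colon P\to M:=L\Gamma\vt P$ given by $\Delta(bu_g)=\lambda_g\otimes bu_g$.
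By regularity, $\Nn_M(\Delta(A))''$ contains $\Delta(P)$.
If $x\in\BB(\ell^2\Gamma)\vt P$ commutes with every $\lambda_g\otimes u_g$, then $(\Id\otimes\tau_P)(x)$ commutes with every $\lambda_g$ and so lies in $R\Gamma$.
Hence $\tau\circ(\Id\otimes\tau_P)$ is a faithful invariant state on $\Nn_M(\Delta(A))'\cap(\BB(\ell^2\Gamma)\vt P)$.

By Proposition~\ref{prop-normaliser} and \eqref{eq-commutants}, there is a non-zero positive $T\in\BB(\ell^2\Gamma)\vt P$ that commutes with $\Delta(A)$ and has $\sum_g(\rho_g\otimes1)T(\rho_g^*\otimes1)$ bounded.
Applying the product of $\tau_P$ and the vector state of $\delta_1$ to this sum shows that $(\Tr\otimes\tau_P)(T)<\infty$.
Thus $T$ is a non-zero vector in the $L^2$-space of $\Tr\otimes\tau_P$.

Suppose that $A\not\prec_PB$, and let $(a_i)$ be a net of unitaries witnessing this.
For finite $F\subseteq\Gamma$ put $e_F:=1_F\otimes1$ and $T_F:=e_FTe_F$.
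Then
\[
|\langle\Delta(a_i)T_F\Delta(a_i)^*,T_F\rangle|\leq\|T\|^2\,\|e_F\Delta(a_i)e_F\|_2^2=\|T\|^2\sum_{g,h\in F}\|E_B(a_iu_{gh^{-1}}^*)\|_2^2\longrightarrow0.
\]
Since $\|T-T_F\|_2\to0$ as $F$ grows, it follows that $\langle\Delta(a_i)T\Delta(a_i)^*,T\rangle\to0$.
But this inner product equals $\|T\|_2^2>0$ for every $i$, a contradiction.
For the last assertion, take $B=L^\infty(X)$ and let $A$ be a Cartan subalgebra.
\end{proof}
\end{theorem}

For groups satisfying (A1), Cartan-rigidity was already proved in \cite{BIP}.
We close with groups satisfying (A2) that lie outside the earlier results quoted in the introduction.

\begin{example}\label{eg-newGroups}
Every countable group embeds in a finitely generated simple group, so let $Q$ be a finitely generated simple group containing $\mathrm{SL}_3(\ZZ)$.
Any two non-elementary relatively hyperbolic groups have a common non-elementary relatively hyperbolic quotient \cite[Theorem~1.4]{AMO}.
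Let $\Gamma$ be such a quotient of $Q*Q$ and an infinite hyperbolic group with property~(T).
Then $\Gamma$ has property~(T), so it is not a non-trivial amalgamated free product.
Every non-trivial quotient of $\Gamma$ contains a copy of $Q$, and hence is neither residually finite, nor hyperbolic, nor weakly amenable.
Nevertheless $\Gamma$ is Cartan-rigid, and $L\Gamma\vt P$ has no regular masa for any non-zero $P$.
\end{example}

\end{document}
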